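\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\AP}{\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Bochner--Riesz Obstruction for Schur Multipliers on Higher Rank Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
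\maketitle

\begin{abstract}
We prove that a simple Lie group of real rank $r\geq2$ fails Lafforgue and de la Salle's approximation property by Schur multipliers on $S^p$ for every $p>\frac{2r}{r-1}$, the Bochner--Riesz exponent of $\R^r$. In particular, the noncommutative $L^p$-space of $SL_n(\Z)$ fails the operator space approximation property for $p>2+\frac2{n-2}$. For split groups the rank can be replaced by $h^\vee-1$, where $h^\vee$ is the dual Coxeter number. As a corollary, the critical exponent is not determined by the real rank, and the value $4$ conjectured in rank two is wrong for all but at most six Lie algebras. The proof transfers multipliers from the group to the paraboloid in $\R^{h^\vee-1}$. For $SL_n(\R)$ we also prove a converse transference.
\end{abstract}

\section{Introduction}

Let $m$ be a bounded function on a product $X\times Y$ of two sets. The Schur multiplier with symbol $m$ is the entrywise product
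$$M_m:(a_{x,y})\mapsto (m(x,y)a_{x,y}).$$
We write $\|m\|_{\M_p}$ for its completely bounded norm on the Schatten class $S^p$. Throughout, $1<p<\infty$. For a function $\varphi$ on a group, $\|\varphi\|_{\M_p}$ refers to the symbol $\varphi(x^{-1}y)$. Following Lafforgue and de la Salle (\cite{LaSa11}), a locally compact group $G$ has the property $\AP$ if there is a net $(\varphi_i)$ in the Fourier algebra $A(G)\subset C_0(G)$ which tends to $1$ uniformly on compact sets and satisfies $\sup_i\|\varphi_i\|_{\M_p}<\infty$. They proved (\cite[Theorem 2.5, Corollary 3.13]{LaSa11}) that, for a lattice $\Gamma$ in a second countable group $G$,
\begin{equation}\label{lattice}
L^p(\LL\Gamma)\text{ has the OAP}\quad\Longrightarrow\quad G\text{ has }\AP.
\end{equation}
Here $\LL\Gamma$ is the group von Neumann algebra and OAP is the operator space approximation property, which is weaker than the completely bounded approximation property. The set of admissible $p$ has been proposed as a way to tell apart the von Neumann algebras of higher rank lattices (see \cite{Sa22}). This program is one of the motivations for the H\"ormander--Mikhlin theorem of \cite{CGPT23} and for the Marcinkiewicz theorem of Chuah/Liu/Mei (\cite{CLM22}).

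The property $\AP$ is symmetric in $p$ and $p'$, so we describe the known results for $p>2$. The group $SL_{2k+1}$ fails it for $p>2+\frac2k$, over $\R$ and over non-Archimedean local fields (\cite{LaSa11,LaSa18}). For $SL_4$ this gives the same range $p>4$ as for $SL_3$. The group $Sp_4(\R)$ fails it for $p>10$ (\cite{La13,LaSa15}). Lai and Liu (\cite{LaLi26}) recently proved that $SL_3$ over a local field does have $\AP$ for $\frac43\leq p\leq4$. As they explain, this confirms for $SL_3(\R)$ a conjecture of Parcet (\cite[Conjecture 3.5]{Pa26}), which predicts the critical exponent $4$ in real rank two.

In this article, we show that the obstruction comes from a Bochner--Riesz problem in a Euclidean space whose dimension can be read from the root system. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group whose Lie algebra contains a split simple real Lie algebra of rank at least $2$ with dual Coxeter number $h^\vee$. If
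\begin{equation}\label{range}
\Big|\frac1p-\frac12\Big|>\frac1{2(h^\vee-1)},
\end{equation}
then $G$ fails $\AP$, and $L^p(\LL\Gamma)$ fails the OAP for every lattice $\Gamma$ in $G$.
\end{theorem}

For $p>2$, condition \eqref{range} reads $p>2+\frac2{h^\vee-2}$. The thresholds are
$$
\begin{array}{c|c|c|c|c|c|c|c}
A_r,\ C_r&B_r&D_r&G_2&F_4&E_6&E_7&E_8\\ \hline
\rule{0pt}{3ex}2+\frac2{r-1}&2+\frac2{2r-3}&2+\frac1{r-2}&3&\frac{16}7&\frac{11}5&\frac{17}8&\frac{29}{14}
\end{array}
$$
So $SL_n(\R)$ fails $\AP$ for $p>2+\frac2{n-2}$, a range previously available for $SL_{2n-3}(\R)$, and $Sp_4(\R)$ fails it for $p>4$.

\begin{corollary}\label{cor:main}
Let $G$ be a connected simple Lie group of real rank $r\geq2$, with arbitrary center.
\begin{itemize}
\item[i)] $G$ fails $\AP$ for all $p>\frac{2r}{r-1}$.
\item[ii)] $G$ fails $\AP$ for all $p>3$, unless its Lie algebra is one of
$$\mathfrak{sl}_3(\R),\quad \mathfrak{sl}_3(\CC),\quad \mathfrak{sl}_3(\mathbb H),\quad \mathfrak e_{6(-26)},\quad \mathfrak{sp}_4(\R),\quad \mathfrak{sp}_4(\CC).$$
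\end{itemize}
\end{corollary}

Part ii) disproves the prediction in rank two, for example for $SO_0(2,4)$ and for the split group $G_2$. Together with \cite{LaLi26}, it also shows that $\AP$ separates $SL_3(\R)$ from $SL_4(\R)$.

Theorem \ref{thm:main} follows from a statement which is valid for every $p$. For $d\geq2$, let $\Omega=[-1,1]^d$ and
$$P(x,y)=s+t+a\cdot b,\qquad x=(s,a),\ y=(t,b)\in\R\times\R^{d-1}.$$
Let $\B$ be the set of smooth functions $\psi$ supported in $[-1,1]$ whose derivatives of orders $0,\dots,2d+2$ are bounded by $1$. For $\mu\geq1$, set
$$B_{p,d}(\mu)=\sup\big\{\|\psi(\lambda P)|_{\Omega\times\Omega}\|_{\M_p}:\ \psi\in\B,\ 0<\lambda\leq\mu\big\}.$$
This measures the completely bounded norm on $L^p(\R^d)$ of a smooth Fourier multiplier adapted to the $\mu^{-1}$-neighborhood of a piece of the paraboloid (Lemma \ref{lem:Fourier}). The Bochner--Riesz conjecture for the paraboloid, in its completely bounded form, is the estimate
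\begin{equation}\label{BR}
B_{p,d}(\mu)\leq C_\varepsilon\mu^\varepsilon\quad\text{for all }\varepsilon>0\text{ and }\Big|\frac1p-\frac12\Big|\leq\frac1{2d}.
\end{equation}

\begin{theorem}\label{thm:BR}
\begin{itemize}
\item[i)] Let $G$ be as in Theorem \ref{thm:main} and $d=h^\vee-1$. If $G$ has $\AP$, then
$$\sum_{k\geq0}\frac1{B_{p,d}(2^k)}=\infty.$$
In particular, $B_{p,d}(2^k)\leq k(\log k)^2$ for infinitely many $k$.
\item[ii)] Let $n\geq3$. For $R\geq1$, let $\Lambda_p(R)$ be the infimum of $\|\varphi\|_{\M_p}$ over all $\varphi\in C_0(SL_n(\R))$ with $\varphi(g)=1$ whenever $\max_{i,j}|g_{ij}|\leq e^R$. Then
$$\liminf_{R\to\infty}\frac{\log\Lambda_p(R)}R>0\quad\Longleftrightarrow\quad\liminf_{\mu\to\infty}\frac{\log B_{p,n-1}(\mu)}{\log\mu}>0.$$
\end{itemize}
\end{theorem}

Theorem \ref{thm:main} is sharp for $SL_3(\R)$ by \cite{LaLi26}. We do not prove that it is sharp for $SL_n(\R)$, $n\geq4$, but Theorem \ref{thm:BR} shows what is at stake. The property $\AP$ at the endpoint would give \eqref{BR} in $\R^{n-1}$ along a sequence of scales. On the other hand, $\Lambda_p(R)$ cannot grow exponentially outside the range \eqref{range} unless \eqref{BR} is false.

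Like the earlier work, the proof follows Lafforgue's strategy (\cite{Laf08}) of showing that multipliers are uniformly Cauchy along a path in the Weyl chamber. In \cite{LaSa11,LaSa18}, a step along a simple root is made inside a block $SL_k$ for which this root is an end node. For a middle root, this uses only half of the coordinates. We use all the decompositions of the root as a sum of two roots at once, and a rescaling by the diagonal group turns the resulting commutators into the polynomial $P$. Mautner's lemma takes the place of spherical functions. Heisenberg commutators play a similar role in Oppenheim's work on Banach property (T) (\cite{Op22}). For symbols on $SL_n(\R)$ which depend only on the norm of the matrix, the exponent $2+\frac2{n-2}$ already appears in Parcet/Ricard/de la Salle (\cite{PaRiSa22}). The closest predecessor of Theorem \ref{thm:BR} i) is de la Salle's theorem (\cite{Sa26}) that the approximation property for $SL_n(\Z)$ implies a form of the Kakeya conjecture in dimensions $d\leq\frac{n+1}2$. The construction in part ii) adapts the entrywise cutoffs of \cite{LaLi26}.

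We prove Theorem \ref{thm:main} and Theorem \ref{thm:BR} i) in Section \ref{sec:proof}. Section \ref{sec:SLn} contains Theorem \ref{thm:BR} ii) and the case of $SL_n$ over non-Archimedean fields. The counterexamples in rank two and Corollary \ref{cor:main} are treated in Section \ref{sec:counter}.

\section{Preliminaries}

We compute $\|m\|_{\M_p}$ as the supremum of the norms on $S^p$ of the Schur multipliers with symbols $(m(x_i,y_j))_{i,j}$, over all finite families $(x_i)$ and $(y_j)$. Repetitions are allowed, and they account for the matrix amplifications. For a continuous symbol on a locally compact space with a $\sigma$-finite Radon measure of full support, this equals the completely bounded norm on the Schatten class of the $L^2$-space (\cite[Theorem 1.19]{LaSa11}; see also \cite[Proposition 2.4]{LaLi26}). We will use the following standard facts.
\begin{itemize}
\item[(S1)] $\|m\|_\infty\leq\|m\|_{\M_p}=\|m\|_{\M_{p'}}$. The norm is submultiplicative, satisfies Minkowski's integral inequality, and $\|u(x)v(y)\|_{\M_p}\leq\|u\|_\infty\|v\|_\infty$.
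\item[(S2)] $\|m(\sigma(x),\sigma'(y))\|_{\M_p}\leq\|m\|_{\M_p}$ for arbitrary maps $\sigma,\sigma'$.
\item[(S3)] If the rows and the columns are split into finitely many pieces, then $\|m\|_{\M_p}$ is at most the sum of the norms of the blocks. If $m$ is supported on blocks with disjoint rows and disjoint columns, then $\|m\|_{\M_p}$ is the supremum of their norms.
\item[(S4)] If $K,K'\subset\R^e$ are compact and $U$ is a neighborhood of $K\times K'$, then $\|m|_{K\times K'}\|_{\M_p}\leq C\|m\|_{C^{2e+1}(U)}$.
\end{itemize}
For (S4), multiply $m$ by a cutoff, expand it in an absolutely convergent Fourier series, and apply (S1).

Fix $d\geq2$ and put $N=2d+1$. Functions of $P$ are regarded as symbols on $\Omega\times\Omega$. We write $\hat\psi(\zeta)=\int\psi(u)e^{-2\pi i\zeta u}du$. Note the scaling identity
\begin{equation}\label{scaling}
P\big((L^2s,La),(L^2t,Lb)\big)=L^2P\big((s,a),(t,b)\big).
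\end{equation}
The lower bound in the next lemma is the Schur form of Herz's necessary condition for Bochner--Riesz means (\cite{He54}).

\begin{lemma}\label{lem:Herz}
There are $c,C>0$ such that, for all $\mu\geq1$,
$$c\max\big\{1,\mu^{d|\frac1p-\frac12|-\frac12}\big\}\leq B_{p,d}(\mu)\leq C\mu^N.$$
\end{lemma}
\begin{proof}
The upper bound follows from (S4), and $B_{p,d}(\mu)\geq c$ follows from (S1). For the remaining bound we may assume $p\leq2$ and $\mu\geq4$. Choose a nonzero $\psi\in\B$ which is the $d$-th derivative of a test function. Then $|\hat\psi(\zeta)|\leq C|\zeta|^{(d-1)/2}$. Let $A$ be the operator on $L^2(\Omega)$ with kernel $\psi(\mu P)$. It is the image of the rank one kernel $1$ under the Schur multiplier, so $\|A\|_p\leq2^dB_{p,d}(\mu)$.

Integrating first in $t$ over the set where $|s|,|a\cdot b|\leq\frac14$, we get $\|A\|_2^2\geq c\mu^{-1}$. To bound the operator norm, let $s,t$ range over $\R$ and take the Fourier transform in these variables. We obtain the direct integral over $\xi\in\R$ of the operators with kernels $\mu^{-1}\hat\psi(\xi/\mu)e^{2\pi i\xi a\cdot b}$. By Plancherel's theorem,
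$$\|A\|_\infty\leq\sup_{\xi\neq0}\mu^{-1}|\hat\psi(\xi/\mu)|\,|\xi|^{-\frac{d-1}2}\leq C\mu^{-\frac{d+1}2}.$$
Now $\|A\|_2^2\leq\|A\|_p^p\|A\|_\infty^{2-p}$ gives $\|A\|_p\geq c\mu^{\frac dp-\frac{d+1}2}$.
\end{proof}

The next lemma is needed only to interpret $B_{p,d}$. Fix $\omega\in C_c^\infty(\R^{d-1})$ equal to $1$ on $[-2,2]^{d-1}$.

\begin{lemma}\label{lem:Fourier}
For $\psi\in\B$ and $\mu\geq1$, let $T_{\psi,\mu}$ be the Fourier multiplier on $L^p(\R^d)$ with symbol $m(\xi',\xi_d)=\omega(\xi')\psi(\mu(\xi_d-|\xi'|^2))$. Then
$$\|\psi(\mu P)\|_{\M_p}\leq\|T_{\psi,\mu}\|_{cb}\leq CB_{p,d}(C\mu).$$
\end{lemma}
\begin{proof}
By Fourier--Schur transference for amenable groups (\cite{NeRi11,CaSa15}), $\|T_{\psi,\mu}\|_{cb}=\|m(\xi-\eta)\|_{\M_p}$. With the bijective substitutions $\xi=(a,s+|a|^2)$ and $\eta=(b/2,-t-|b|^2/4)$, we have
$$m(\xi-\eta)=\omega(a-b/2)\,\psi(\mu P).$$
This gives the first inequality. For the second, tile $\R^d$ by unit cubes. Since $m$ is supported in a fixed compact set, $m(\xi-\eta)$ is a sum of boundedly many block diagonal symbols. Each block can be translated into a fixed compact set, where (S4) and \eqref{scaling} apply.
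\end{proof}

Our transference is exact only up to a small uniform error. For $T\geq1$ and $m\in C(\Omega\times\Omega)$, we therefore set
$$[m]_T=\inf\big\{\|m_1\|_{\M_p}+T\|m-m_1\|_\infty:\ m_1\in C(\Omega\times\Omega)\big\}.$$
This norm increases with $T$, and $\|m\|_\infty\leq[m]_T\leq T\|m\|_\infty$. In particular, it satisfies Minkowski's inequality for Bochner integrals in $C(\Omega\times\Omega)$. For smooth symbols the error can be removed.

\begin{lemma}\label{lem:mollify}
Let $\psi\in\B$, $\mu\geq1$, $0<\lambda\leq\mu$ and $T=(4\mu)^{N(N+1)}$. Then
$$\|\psi(\lambda P)\|_{\M_p}\leq C\big(1+[\psi(4\lambda P)]_T\big).$$
\end{lemma}
\begin{proof}
By \eqref{scaling}, it suffices to bound the norm of $m=\psi(4\lambda P)$ on $\frac12\Omega\times\frac12\Omega$. Let $h=(4\mu)^{-N-1}$, and let $\rho_h=h^{-2d}\rho(\cdot/h)$ for a fixed smooth probability density $\rho$ supported in $[-1,1]^{2d}$. Given $m_1\in C(\Omega\times\Omega)$, write on $\frac34\Omega\times\frac34\Omega$
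$$m=\rho_h*m_1+\rho_h*(m-m_1)+(m-\rho_h*m).$$
The first term is an average of translates of $m_1$, so its norm is at most $\|m_1\|_{\M_p}$. The second has $C^N$-norm at most $Ch^{-N}\|m-m_1\|_\infty=CT\|m-m_1\|_\infty$. The third has $C^N$-norm at most $Ch\|m\|_{C^{N+1}}\leq C$. We conclude by (S4).
\end{proof}

We now fix some notation from Lie theory (see \cite[Chapter VI]{Kn02}). Let $\g$ be a noncompact simple real Lie algebra, $\theta$ a Cartan involution, and $\mathfrak a$ a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$. Assume that the restricted root system is reduced, and choose simple roots. We use the Euclidean norm on $\g$ defined by $\theta$ and the Killing form, for which the root spaces $\g_\gamma$ are orthogonal. For a simple root $\alpha$, write
\begin{equation}\label{decomp}
\g=(\g_0\oplus\n^-)\oplus\g_\alpha\oplus\n_\alpha,\qquad\n^-=\bigoplus_{\gamma<0}\g_\gamma,\quad\n_\alpha=\bigoplus_{\gamma>0,\,\gamma\neq\alpha}\g_\gamma,
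\end{equation}
and let $\pr_\alpha$ be the orthogonal projection onto $\g_\alpha$. The subalgebra $\g_\alpha$ is abelian, because $2\alpha$ is not a root. For $H\in\mathfrak a$, let $\ell(H)$ be the minimum of $\beta(H)$ over the simple roots $\beta$. Let $H_0\in\mathfrak a$ be the element with $\beta(H_0)=1$ for all simple $\beta$.

\begin{definition}
We say that such a Lie algebra $\g$ has {\it width at least $d$} if, for every simple root $\alpha$, there are $Z_\alpha\in\g_\alpha\setminus\{0\}$, $X_1,\dots,X_{d-1}\in\n_\alpha$ and $Y_1,\dots,Y_{d-1}\in\n^-$ such that
\begin{equation}\label{width}
\pr_\alpha[X_i,Y_j]=\delta_{ij}Z_\alpha.
\end{equation}
\end{definition}

No condition is imposed on the other components of $[X_i,Y_j]$.

\begin{lemma}\label{lem:roots}
A split simple Lie algebra of rank at least $2$ has width at least $h^\vee-1$.
\end{lemma}
\begin{proof}
For a root $\alpha$, let $\nu(\alpha)$ be the number of unordered pairs of roots with sum $\alpha$. If $\alpha$ is simple, each such pair consists of a positive root $\gamma_i\neq\alpha$ and a negative root $\gamma_i'$. Since $\g$ is split, $[\g_{\gamma_i},\g_{\gamma_i'}]$ is the line $\g_\alpha$. Also $\gamma_i+\gamma_j'\neq\alpha$ for $i\neq j$. So suitably normalized root vectors $X_i\in\g_{\gamma_i}$ and $Y_i\in\g_{\gamma_i'}$ satisfy \eqref{width}. It remains to see that $\nu(\alpha)\geq h^\vee-2$.

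The number $\nu(\alpha)$ is invariant under the Weyl group, so it depends only on the length of $\alpha$. For long roots, we may take $\alpha$ to be the highest root. By the definition of $h^\vee$, we have $\sum_{\gamma>0}\langle\gamma,\alpha^\vee\rangle=2h^\vee-2$. The term $\gamma=\alpha$ equals $2$ and every other term is $0$ or $1$. So there are $2h^\vee-4$ roots with $\langle\gamma,\alpha^\vee\rangle=1$. The map $\gamma\mapsto\alpha-\gamma=-s_\alpha\gamma$ groups them into $h^\vee-2$ pairs with sum $\alpha$.

For short roots we list the pairs in the usual coordinates.
\begin{itemize}
\item[$B_r$:] $e_1=(e_1\pm e_j)+(\mp e_j)$, $j\geq2$. These are $2r-2$ pairs, and $h^\vee-2=2r-3$.
\item[$C_r$:] $e_1+e_2=(e_1\pm e_j)+(e_2\mp e_j)=2e_1+(e_2-e_1)=2e_2+(e_1-e_2)$, $j\geq3$. These are $2r-2$ pairs, and $h^\vee-2=r-1$.
\item[$F_4$:] $e_1$ has six pairs from $B_4$ and four pairs $\frac12(1,\epsilon),\frac12(1,-\epsilon)$ with $\epsilon\in\{\pm1\}^3$. Here $h^\vee-2=7$.
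\item[$G_2$:] A short root is the sum of the two short roots at angles $\pm60^\circ$ from it, and of the long root at $\pm30^\circ$ and the short root at $\mp120^\circ$. These are three pairs, and $h^\vee-2=2$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In the next three lemmas, $G$ is a connected Lie group whose Lie algebra $\g$ has width at least $d\geq2$. We write $e^X$ for $\exp X$. For a function $\phi$ on $G$, let $\operatorname{Lip}(\phi)$ be the least constant $L$ with
$$|\phi(e^Xge^Y)-\phi(g)|\leq L(|X|+|Y|),\qquad g\in G,\ X,Y\in\g,$$
and put $\|\phi\|_*=\|\phi\|_{\M_p}+\operatorname{Lip}(\phi)$. The main step is the following transference.

\begin{lemma}\label{lem:transfer}
Let $\|\phi\|_*\leq1$, let $\alpha$ be a simple root, $H\in\mathfrak a$, and $f(u)=\phi(e^He^{uZ_\alpha})$. If $1\leq S\leq e^{\ell(H)/20}$, then
$$[f(\lambda P+r)]_S\leq C\qquad\text{for all }|\lambda|,|r|\leq S.$$
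The constant $C$ depends only on $G$ and the vectors in \eqref{width}.
\end{lemma}
\begin{proof}
The left side is at most $S$, so we may assume that $S$ is large. Put $Z=Z_\alpha$, $\eta=S^{-2}$, $\lambda'=\lambda/S$ and $r'=r/S$. For $(s,a),(t,b)\in\Omega$, let $X=\lambda'\sum_ia_iX_i$, $Y=\sum_jb_jY_j$, and
$$x=\exp\big(\eta X+\eta^2(\lambda's+r')Z\big),\qquad y=\exp\big(\eta Y+\eta^2\lambda'tZ\big).$$
Thus $x$ depends only on $(s,a)$ and $y$ depends only on $(t,b)$. All the parameters other than $\eta$ lie in a fixed compact set, and the error terms below are uniform in them.

By \eqref{decomp}, the map $(Q,W,V)\mapsto e^Qe^We^V$ from $(\g_0\oplus\n^-)\times\g_\alpha\times\n_\alpha$ to $G$ is a diffeomorphism near $0$. So $xy=e^Qe^We^V$ with $Q,W,V=O(\eta)$. Comparing the terms of first order, we get
$$Q=\eta Y+O(\eta^2),\qquad W=O(\eta^2),\qquad V=\eta X+O(\eta^2).$$
The Baker--Campbell--Hausdorff formula, applied to both sides, now gives
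$$Q+W+V+\tfrac{\eta^2}2[Y,X]=\eta(X+Y)+\eta^2\big(\lambda'(s+t)+r'\big)Z+\tfrac{\eta^2}2[X,Y]+O(\eta^3).$$
Applying $\pr_\alpha$ and using \eqref{width}, we obtain
\begin{equation}\label{W}
W=\eta^2(\lambda'P+r')Z+O(\eta^3).
\end{equation}

Next we magnify $W$ without magnifying $Q$ or $V$. Let $E=s_\alpha H_0$. Then $\alpha(E)=-1$. Since $s_\alpha$ permutes the other positive roots, they are all positive on $E$. For a simple root $\beta$ we have $\beta(E)=1-\langle\beta,\alpha^\vee\rangle\leq4$. Let
$$\tau=5\log S\leq\tfrac14\ell(H),\qquad D_1=e^{H-\tau E},\qquad D_2=e^{\tau E}.$$
All positive roots are nonnegative on $H-\tau E$, so $\Ad(D_1)$ is a contraction on $\g_0\oplus\n^-$. The map $\Ad(D_2^{-1})$ is a contraction on $\n_\alpha$ and is multiplication by $S^5$ on $\g_\alpha$. By \eqref{W}, $S^5W=(\lambda P+r)Z+W'$ with $W'\in\g_\alpha$ and $|W'|\leq C/S$. Since $\g_\alpha$ is abelian,
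$$D_1xyD_2=e^{\Ad(D_1)Q}\;e^He^{(\lambda P+r)Z}\;e^{W'}e^{\Ad(D_2^{-1})V}.$$
Therefore $|\phi(D_1xyD_2)-f(\lambda P+r)|\leq C/S$. By (S2), the continuous symbol $m_1=\phi((D_1x)(yD_2))$ on $\Omega\times\Omega$ has $\|m_1\|_{\M_p}\leq1$.
\end{proof}

We have no control on the shape of the function $f$. The next lemma, based on a Calder\'on type reproducing formula, replaces it by an arbitrary bump function.

\begin{lemma}\label{lem:reproduce}
Let $T\geq1$ and let $f$ be a smooth function on $\R$. Suppose that, for $j=0,1,2$,
$$\|f^{(j)}\|_\infty\leq1\quad\text{and}\quad[f^{(j)}(\lambda P+r)]_T\leq1\quad\text{for all }|\lambda|,|r|\leq T^2.$$
Then $|f'(0)|\,[\psi(\mu P)]_T\leq C$ for all $\psi\in\B$ and $0<\mu\leq T$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
Define $\Psi$ by $\hat\Psi(\zeta)=|\zeta|\hat\psi(\zeta)$. It is a constant multiple of the Hilbert transform of $\psi'$. The functions $\psi'$ and $\psi''$ have mean zero, are supported in $[-1,1]$ and have bounded derivatives. Hence
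$$|\Psi(v)|+|\Psi'(v)|\leq C(1+|v|)^{-2},\qquad\int\Psi=0.$$
For $\lambda\neq0$, let $I_\lambda(u)=\int f'(\lambda(u-v))\Psi(v)\,dv$. Integration by parts and the cancellation of $\Psi$ give
\begin{align}
I_\lambda(u)&=\lambda^{-1}\int f(\lambda u-\lambda v)\Psi'(v)\,dv,\label{I1}\\
I_\lambda(u)&=\int\big(f'(\lambda u-\lambda v)-f'(\lambda u)\big)\Psi(v)\,dv.\label{I2}
\end{align}
Since $\min\{1,|\lambda v|\}\leq|\lambda v|^{1/2}$, these formulas imply
\begin{equation}\label{Isup}
\|I_\lambda\|_\infty\leq C\|f\|_{C^2}\min\{|\lambda|^{1/2},|\lambda|^{-1}\}.
\end{equation}
We claim that
\begin{equation}\label{Calderon}
\int_\R I_\lambda(u)\,\frac{d\lambda}{|\lambda|}=f'(0)\psi(u).
\end{equation}
For $f(u)=e^{2\pi i\xi u}$ with $\xi\neq0$, we have $I_\lambda(u)=f'(0)e^{2\pi i\lambda\xi u}\hat\Psi(\lambda\xi)$, and \eqref{Calderon} is the Fourier inversion formula. By Fubini's theorem it holds for $f\in C_c^\infty(\R)$. In general, multiply $f$ by $\kappa(\cdot/k)$, where $\kappa\in C_c^\infty(\R)$ equals $1$ near $0$, and let $k\to\infty$. Dominated convergence applies because of \eqref{Isup}.

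It remains to estimate $[I_\lambda(\mu P)]_T$. For $|\lambda|>T$, it is at most $CT/|\lambda|$ by \eqref{Isup}. For $1\leq|\lambda|\leq T$, we use \eqref{I1}. The hypothesis applies when $|v|\leq T$, and otherwise we use $[\,\cdot\,]_T\leq T\|\cdot\|_\infty$. So
$$[I_\lambda(\mu P)]_T\leq\frac1{|\lambda|}\Big(\int_{|v|\leq T}|\Psi'|+T\int_{|v|>T}|\Psi'|\Big)\leq\frac C{|\lambda|}.$$
For $|\lambda|<1$, we use \eqref{I2}. When $|v|\leq T^2$, the hypotheses on $f'$ and $f''$ give
$$[f'(\lambda\mu P-\lambda v)-f'(\lambda\mu P)]_T\leq\min\{2,|\lambda v|\}\leq2|\lambda v|^{1/2}.$$
For all $v$, the left side is at most $2T|\lambda v|^{1/2}$. So
$$[I_\lambda(\mu P)]_T\leq2|\lambda|^{\frac12}\Big(\int|v|^{\frac12}|\Psi(v)|\,dv+T\int_{|v|>T^2}|v|^{\frac12}|\Psi(v)|\,dv\Big)\leq C|\lambda|^{\frac12}.$$
We integrate the three bounds against $d\lambda/|\lambda|$ and apply \eqref{Calderon}.
\end{proof}

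To obtain Lipschitz functions, we regularize. For $\chi_1,\chi_2\in C_c^\infty(G)$ and a bounded continuous function $\varphi$, let
$$\varphi_{\chi_1,\chi_2}(g)=\iint\chi_1(x)\varphi(xgy)\chi_2(y)\,dx\,dy.$$
The group $G$ is unimodular, so translations of $g$ can be moved onto $\chi_1$ and $\chi_2$. With (S1) and (S2), this gives
\begin{equation}\label{smooth}
\|\varphi_{\chi_1,\chi_2}\|_*\leq C\|\varphi\|_{\M_p},
\end{equation}
uniformly for $\chi_1,\chi_2$ in a bounded subset of $C_c^\infty(G)$. A right translate of $\varphi_{\chi_1,\chi_2}$, or its derivative along a left invariant vector field, has the same form with $\chi_2$ replaced by a translate or a derivative. We fix a probability density $\chi\in C_c^\infty(G)$ and write $\tilde\varphi=\varphi_{\chi,\chi}$.

\begin{lemma}\label{lem:step}
Let $c_0=\frac1{80N(N+1)}$. There is a constant $C$ such that
$$|\tilde\varphi(e^{H+H_0})-\tilde\varphi(e^H)|\leq\frac{C\|\varphi\|_{\M_p}}{B_{p,d}(e^{c_0\ell(H)})}$$
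for all bounded continuous $\varphi$ and all $H\in\mathfrak a$ with $\ell(H)\geq0$.
\end{lemma}
\begin{proof}
Normalize $\|\varphi\|_{\M_p}=1$ and put $\mu=e^{c_0\ell(H)}$. We may assume $\mu\geq4$, since the left side is at most $2$. Then $T=(4\mu)^{N(N+1)}$ satisfies $4\mu\leq T$ and $T^2\leq e^{\ell(H)/20}$.

The brackets $[Z_\alpha,\theta Z_\alpha]$, for $\alpha$ simple, are nonzero multiples of the simple coroots and so span $\mathfrak a$. The group generated by a family of one-parameter subgroups is the analytic subgroup whose Lie algebra they generate. Hence we can fix a factorization $e^{H_0}=g_1\cdots g_k$, in which each $g_j$ is of the form $e^{rZ_\alpha}$ or $e^Y$ with $Y\in\n^-$. With $w_j=g_{j+1}\cdots g_k$, we have
$$\tilde\varphi(e^{H+H_0})-\tilde\varphi(e^H)=\sum_{j=1}^k\big(\tilde\varphi(e^Hg_jw_j)-\tilde\varphi(e^Hw_j)\big).$$

Suppose $g_j=e^Y$ with $Y\in\n^-$. Then $e^Hg_j=e^{\Ad(e^H)Y}e^H$. By \eqref{smooth} and Lemma \ref{lem:Herz}, the $j$-th term is bounded by $Ce^{-\ell(H)}\leq C\mu^{-N}\leq C/B_{p,d}(\mu)$.

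Suppose $g_j=e^{rZ_\alpha}$. For $|v|\leq|r|$, let
$$\phi_v(g)=\tilde\varphi(ge^{vZ_\alpha}w_j),\qquad f_v(u)=\phi_v(e^He^{uZ_\alpha}).$$
The $j$-th term equals $\int_0^rf_v'(0)\,dv$. By \eqref{smooth}, the function $\phi_v$ and its first two derivatives along the left invariant field $Z_\alpha$ have $\|\cdot\|_*\leq C$. We apply Lemma \ref{lem:transfer} to these three functions with $S=T^2$. Since $[\,\cdot\,]_T\leq[\,\cdot\,]_S$, a fixed multiple of $f_v$ satisfies the hypotheses of Lemma \ref{lem:reproduce}. So
$$|f_v'(0)|\big(1+[\psi(4\lambda P)]_T\big)\leq C,\qquad\psi\in\B,\ 0<\lambda\leq\mu.$$
Lemma \ref{lem:mollify} gives $|f_v'(0)|B_{p,d}(\mu)\leq C$, which is the required bound.
\end{proof}

\begin{theorem}\label{thm:width}
Let $G$ be a connected Lie group whose Lie algebra contains a simple subalgebra of width at least $d\geq2$. If $\sum_kB_{p,d}(2^k)^{-1}<\infty$, then $G$ fails $\AP$. This is the case whenever $|\frac1p-\frac12|>\frac1{2d}$.
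\end{theorem}
\begin{proof}
Let $G_1$ be the simply connected group of the subalgebra and $\iota:G_1\to G$ the induced homomorphism. For $\varphi\in C_0(G)$, let $\tilde\varphi$ be the regularization of $\varphi\circ\iota$ on $G_1$. The operator $\Ad(\iota(e^{kH_0}))$ has the eigenvalue $e^k$. So $\iota(e^{kH_0})$ leaves every compact subset of $G$, and $\tilde\varphi(e^{kH_0})\to0$. By Lemma \ref{lem:step} and (S2),
\begin{equation}\label{decay}
|\tilde\varphi(e^{kH_0})|\leq C\|\varphi\|_{\M_p}\sum_{j\geq k}\frac1{B_{p,d}(e^{c_0j})},\qquad k\geq0.
\end{equation}
Since $B_{p,d}$ is nondecreasing, the hypothesis implies that this series converges. Suppose $\varphi_i\in C_0(G)$, $\|\varphi_i\|_{\M_p}\leq K$, and $\varphi_i\to1$ uniformly on compact sets. For a fixed large $k$, \eqref{decay} gives $|\tilde\varphi_i(e^{kH_0})|\leq\frac12$ for all $i$. This contradicts $\tilde\varphi_i(e^{kH_0})\to1$. The last assertion follows from Lemma \ref{lem:Herz}.
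\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main} and of Theorem \ref{thm:BR} i).} By Lemma \ref{lem:roots}, Theorem \ref{thm:width} applies with $d=h^\vee-1$. The statement on lattices follows from \eqref{lattice}.\qed

\section{The groups $SL_n$}\label{sec:SLn}

\subsection{The converse transference}

Let $n\geq3$ and $d=n-1$. Fix a smooth function $\psi_0$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

\begin{lemma}\label{lem:inner}
For every integer $k\geq1$, the symbol $\psi_0(u\cdot v)$, restricted to $u,v\in\R^n$ with $|u|,|v|\leq2^k$, has $\M_p$-norm at most $Ck^2B_{p,d}(4^k)$.
\end{lemma}
\begin{proof}
Split the range of $u$ into the shells $2^{i-1}<|u|\leq2^i$, $-k<i\leq k$, and the ball $|u|\leq2^{-k}$, to which we give the index $i=-k$. Split the range of $v$ in the same way, with index $j$. By (S3), it suffices to bound each block by $CB_{p,d}(4^k)$. After rescaling, the symbol on a block is $\psi_0(\lambda u\cdot v)$ with $|u|,|v|\leq1$ and $\lambda=2^{i+j}$. If $\lambda\leq1$, its norm is at most $C$ by (S4).

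If $\lambda>1$, then $\frac12\leq|u|,|v|\leq1$. By compactness and (S3), it suffices to prove the bound on a product neighborhood of each such pair $(u_0,v_0)$, chosen independently of $\lambda$. If $u_0\cdot v_0\neq0$, the symbol vanishes near $(u_0,v_0)$ for large $\lambda$, and (S4) covers the other $\lambda$. If $u_0\cdot v_0=0$, choose orthonormal coordinates in which $u_0$ and $v_0$ are positive multiples of the first and the second basis vector. Near $(u_0,v_0)$ we can write
$$u=u_1(1,s,a),\qquad v=v_2(t,1,b),\qquad u\cdot v=u_1v_2P,$$
with $(s,a),(t,b)\in\Omega$ and $u_1,v_2\in[\frac14,1]$. Take $\kappa\in C_c^\infty(\R)$ equal to $1$ on $[-\log16,0]$. Fourier inversion in $z$ gives
$$\kappa(z)\psi_0(e^zw)=\int e^{i\tau z}\Phi_\tau(w)\,d\tau.$$
The functions $\Phi_\tau$ are supported in a fixed interval $[-L,L]$ with $L\geq1$, and $\|\Phi_\tau\|_{C^{2d+2}}\leq C(1+|\tau|)^{-2}$. Thus $\Phi_\tau(L\,\cdot)\in C(1+|\tau|)^{-2}\B$. The symbol equals $\int u_1^{i\tau}v_2^{i\tau}\Phi_\tau(\lambda P)\,d\tau$, so its norm is at most $CB_{p,d}(\lambda)$.
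\end{proof}

\noindent{\it Proof of Theorem \ref{thm:BR} ii).} Suppose $B_{p,d}(\mu)\geq\mu^\varepsilon$ for large $\mu$, and let $\varphi$ be as in the definition of $\Lambda_p(R)$. For $x,y$ in the support of $\chi$, the entries of $xe^{kH_0}y$ are at most $Ce^{nk}$. So $\tilde\varphi(e^{kH_0})=1$ for $k=\lfloor\frac R{2n}\rfloor$ and $R$ large. By \eqref{decay}, $\|\varphi\|_{\M_p}\geq ce^{\varepsilon c_0k}$. This proves one implication.

For the other, it suffices to show that
\begin{equation}\label{upper}
\Lambda_p(R)\leq C\big(R^2B_{p,d}(e^{CR})\big)^{n^2},\qquad R\geq1.
\end{equation}
As in \cite{LaLi26}, we use a product of entrywise cutoffs and localize it to bounded blocks. Let
$$\varphi_R(g)=\prod_{i,j=1}^n\psi_0(e^{-R}g_{ij}).$$
This function is admissible for $\Lambda_p(R)$. Let $o$ be the base point of the symmetric space $SL_n(\R)/SO(n)$. If $\varphi_R(x^{-1}y)\neq0$, then the distance from $xo$ to $yo$ is at most $C_0R$.

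Homogeneous Hadamard manifolds have finite Nagata dimension (\cite{LaSc05}). This means that there are constants $J$ and $C_1$ with the following property. For every $\rho>0$, the space is covered by $J$ families of sets of diameter at most $C_1\rho$, such that points in distinct members of one family are more than $\rho$ apart. We may take all these sets to be disjoint. Choose $\rho=2C_0R$.

By (S3), it suffices to consider the rows $x$ for which $xo$ lies in a member $V$ of one fixed family. Let $V'$ be the set of points within distance $C_0R$ of some point of $V$. The sets $V'$ are pairwise disjoint, and the symbol is supported on the blocks $\{xo\in V,\ yo\in V'\}$. So it suffices to consider one block. After a common left translation of $x$ and $y$, all entries of $x^{-1}$ and $y$ on this block are at most $e^{CR}$. Each of the $n^2$ factors of $\varphi_R(x^{-1}y)$ has the form $\psi_0(u\cdot v)$, where $u$ is $e^{-R}$ times a row of $x^{-1}$ and $v$ is a column of $y$. Now \eqref{upper} follows from Lemma \ref{lem:inner}, (S1) and (S2).\qed

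\subsection{The case of non-Archimedean fields}

For $SL_n$ over a non-Archimedean field the transference is an exact matrix identity. The test matrix below is of the kind used in \cite{LaSa11}. The new point is that \eqref{Heis} involves all the $n-2$ coordinates, for every $i$.

\begin{theorem}\label{thm:padic}
Let $F$ be a non-Archimedean local field, $n\geq3$ and $|\frac1p-\frac12|>\frac1{2(n-1)}$. Then $SL_n(F)$ fails $\AP$, and $L^p(\LL\Gamma)$ fails the OAP for every lattice $\Gamma$ in $SL_n(F)$.
\end{theorem}
\begin{proof}
We may assume $p>2$, so that $\sigma=\frac{n-2}2-\frac{n-1}p>0$. Let $\OO$ be the ring of integers, $\pi$ a uniformizer, $q$ the cardinality of the residue field, and $K=SL_n(\OO)$. Averaging over $K\times K$ preserves $C_0$ and the convergence to $1$, and does not increase the multiplier norm. So we only consider $K$-bi-invariant functions $\varphi$.

Fix $1\leq i<n$ and let $E_{j,k}$ be the matrix units. For $z\in F$, and for $a,b\in F^{n-2}$ indexed by $j\neq i,i+1$, put $U(z)=I+zE_{i,i+1}$ and
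$$X(a)=I+\sum_{j<i}a_jE_{j,i+1}+\sum_{j>i+1}a_jE_{i,j},\qquad Y(b)=I-\sum_{j<i}b_jE_{i,j}+\sum_{j>i+1}b_jE_{j,i+1}.$$
The matrix $Y(b)$ is lower triangular, $U(z)$ commutes with $X(a)$ and $Y(b)$, and
\begin{equation}\label{Heis}
X(a)Y(b)=Y(b)\,U(a\cdot b)\,X(a).
\end{equation}
Let $D=\operatorname{diag}(\pi^{-k_1},\dots,\pi^{-k_n})\in SL_n(F)$, with all gaps $k_j-k_{j+1}$ at least $\ell$ for an integer $\ell\geq1$. For $a,b\in\OO^{n-2}$, both $X(a)$ and $DY(\pi^{-\ell}b)D^{-1}$ lie in $K$. Hence, for $s,t\in\OO$,
$$\varphi\big(DU(\pi^{-\ell}s)X(a)\cdot Y(\pi^{-\ell}b)U(\pi^{-\ell}t)\big)=f(s+t+a\cdot b),$$
where $f(z)=\varphi(DU(\pi^{-\ell}z))$. The function $f$ is defined on the ring $\mathcal R=\OO/\pi^\ell\OO$, which has $Q=q^\ell$ elements. By (S2), the symbol $f(P)$ on $\mathcal R^{n-1}\times\mathcal R^{n-1}$ has norm at most $\|\varphi\|_{\M_p}$.

Let $h=\pi^{\ell-1}\in\mathcal R$ and consider the matrix
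$$A=1_{\{P=h\}}-1_{\{P=0\}}=\sum_{\xi}\big(\overline{\xi(h)}-1\big)\,\frac{\xi(s)\xi(t)}Q\,\xi(a\cdot b),$$
where $\xi$ runs over the additive characters of $\mathcal R$. The terms have orthogonal ranges and orthogonal supports. Every nonzero ideal of $\mathcal R$ contains $h$. So if $\xi(h)\neq1$, the matrix $(\xi(a\cdot b))_{a,b}$ is $Q^{\frac{n-2}2}$ times a unitary. Thus $\|A\|_p\leq2Q^{\frac{n-2}2+\frac{n-1}p}$. The entries of $M_{f(P)}(A)$ add up to $Q^{2n-3}(f(h)-f(0))$, and this sum is at most $Q^{n-1}\|M_{f(P)}(A)\|_p$ in absolute value. Therefore
$$|f(h)-f(0)|\leq2q^{-\sigma\ell}\|\varphi\|_{\M_p}.$$

Let $D_i$ be the diagonal matrix with entries $\pi^{-1},\pi$ at the places $i,i+1$ and $1$ elsewhere. The identity
$$\begin{pmatrix}1&\pi^{-1}\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\\pi&1\end{pmatrix}\begin{pmatrix}\pi^{-1}&0\\0&\pi\end{pmatrix}\begin{pmatrix}\pi&1\\-1&0\end{pmatrix}$$
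shows that $DU(\pi^{-1})\in KDD_iK$. So we have proved
$$|\varphi(DD_i)-\varphi(D)|\leq2q^{-\sigma\ell}\|\varphi\|_{\M_p},\qquad1\leq i<n.$$
The matrix $\Delta=\prod_iD_i^{i(n-i)}$ has all its gaps equal to $2$. We pass from $\Delta^k$ to $\Delta^{k+1}$ in at most $n^3$ such steps, along which the gaps are at least $2k-n^3$. Summing, we get $|\varphi(\Delta^k)|\leq Cq^{-2\sigma k}\|\varphi\|_{\M_p}$ for $\varphi\in C_0$ and $k\geq n^3$. We conclude as in the proof of Theorem \ref{thm:width}, and apply \eqref{lattice}.
\end{proof}

\section{Discussions}

\subsection{Counterexamples in rank two}\label{sec:counter}

\begin{enumerate}
\item The split Lie algebra $\g_{2(2)}$ has real rank two and $h^\vee=4$. So it has width at least $3$.

\item The Lie algebra $\mathfrak{so}(2,4)\cong\mathfrak{su}(2,2)$ also has width at least $3$. Its restricted root system is $B_2$, with simple roots $e_1-e_2$ and $e_2$. For $\alpha=e_2$, we use the split subalgebra $\mathfrak{so}(2,3)$, which contains $\mathfrak a$. The proof of Lemma \ref{lem:roots} provides two pairs $X_i,Y_i$ in it. For $\alpha=e_1-e_2$, identify $\mathfrak{so}(2,4)$ with $\Lambda^2\R^{2,4}$. Let $v_{\pm1},v_{\pm2}\in\R^{2,4}$ be vectors of weights $\pm e_1,\pm e_2$, and let $V_0$ be the definite plane orthogonal to them. Then $\g_{e_1}=v_1\wedge V_0$, $\g_{-e_2}=v_{-2}\wedge V_0$, and
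$$[v_1\wedge w,v_{-2}\wedge w']=\pm\langle w,w'\rangle\,v_1\wedge v_{-2},\qquad w,w'\in V_0,$$
with a fixed sign. An orthonormal basis of $V_0$ gives two pairs satisfying \eqref{width}.
\end{enumerate}

By Theorem \ref{thm:width}, the corresponding groups fail $\AP$ for $3<p\leq4$. The group $SL_3(\R)$ has the same real rank and has $\AP$ for these $p$ by \cite{LaLi26}.

\medskip

\noindent{\it Proof of Corollary \ref{cor:main}.} By \cite[Th\'eor\`eme 7.2]{BoTi65}, a simple Lie algebra of real rank $r$ contains a split simple subalgebra of rank $r$, whose roots are the restricted roots $\gamma$ for which $2\gamma$ is not a root. Every reduced irreducible root system of rank $r$ has $h^\vee\geq r+1$. So i) follows from Theorem \ref{thm:main}, and it implies ii) for $r\geq3$.

By the classification (\cite[Chapter VI and Appendix C]{Kn02}), the simple Lie algebras of real rank two, other than the six listed in ii), are $\g_{2(2)}$, $\g_2(\CC)$ and
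$$\mathfrak{so}(2,k)\ (k\geq4),\quad\mathfrak{su}(2,k),\ \mathfrak{sp}(2,k)\ (k\geq2),\quad\mathfrak{so}^*(10),\quad\mathfrak e_{6(-14)}.$$
The first two contain $\g_{2(2)}$. The others contain $\mathfrak{so}(2,4)$, because $\mathfrak{sp}(2,k)\supset\mathfrak{su}(2,k)\supset\mathfrak{su}(2,2)$, $\mathfrak{so}^*(10)\supset\mathfrak{so}^*(8)\cong\mathfrak{so}(2,6)$ and $\mathfrak e_{6(-14)}\supset\mathfrak{so}(2,8)$. We apply Theorem \ref{thm:width} with $d=3$.\qed

\subsection{The remaining exponents}

\begin{remark}
If $\LL\Gamma$ embeds in a finite von Neumann algebra $\M$ with preservation of the trace, then $L^p(\LL\Gamma)$ is completely complemented in $L^p(\M)$. Suppose $L^p(\M)$ has the OAP for one $p>3$. By Corollary \ref{cor:main} and \eqref{lattice}, there is then no such embedding for any lattice in a higher rank simple Lie group outside the six listed cases. This applies to $PSL_4(\Z)$ and $G_2(\Z)$, for which the earlier results required $p>4$.
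\end{remark}

\begin{remark}
The summability condition in Theorem \ref{thm:width} is much weaker than the failure of \eqref{BR}. A lower bound $B_{p,n-1}(\mu)\geq c(\log\mu)^{1+\varepsilon}$ would already exclude $\AP$ for $SL_n(\R)$. So a positive answer to the question below requires precise control of the logarithmic losses in the Bochner--Riesz problem.
\end{remark}

\noindent{\bf Open Question.} Let $n\geq4$. Does $SL_n(\R)$ have $\AP$ for $p=2+\frac2{n-2}$, or at least for one $p\neq2$?

\begin{thebibliography}{99}

\bibitem{BoTi65} A. Borel, J. Tits, Groupes r\'eductifs, Publ. Math. Inst. Hautes \'Etudes Sci. 27 (1965), 55--150.

\bibitem{CaSa15} M. Caspers, M. de la Salle, Schur and Fourier multipliers of an amenable group acting on non-commutative $L^p$-spaces, Trans. Amer. Math. Soc. 367 (2015), 6997--7013.

\bibitem{CLM22} C. Y. Chuah, Z.-C. Liu, T. Mei, A Marcinkiewicz multiplier theory for Schur multipliers, arXiv:2209.13108.

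\bibitem{CGPT23} J. M. Conde-Alonso, A. M. Gonz\'alez-P\'erez, J. Parcet, E. Tablate, Schur multipliers in Schatten-von Neumann classes, Ann. of Math. 198 (2023), 1229--1260.

\bibitem{He54} C. S. Herz, On the mean inversion of Fourier and Hankel transforms, Proc. Nat. Acad. Sci. U.S.A. 40 (1954), 996--999.

\bibitem{Kn02} A. W. Knapp, {\em Lie groups beyond an introduction}, second edition, Birkh\"auser, Boston, 2002.

\bibitem{La13} T. de Laat, Approximation properties for noncommutative $L^p$-spaces associated with lattices in Lie groups, J. Funct. Anal. 264 (2013), 2300--2322.

\bibitem{LaSa15} T. de Laat, M. de la Salle, Strong property (T) for higher-rank simple Lie groups, Proc. Lond. Math. Soc. 111 (2015), 936--966.

\bibitem{LaSa18} T. de Laat, M. de la Salle, Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders, J. Reine Angew. Math. 737 (2018), 49--69.

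\bibitem{Laf08} V. Lafforgue, Un renforcement de la propri\'et\'e (T), Duke Math. J. 143 (2008), 559--602.

\bibitem{LaSa11} V. Lafforgue, M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, Duke Math. J. 160 (2011), 71--116.

\bibitem{LaLi26} X. Lai, S. Liu, Sharp exponents for completely bounded Schur approximation on $SL_3$ groups, arXiv:2612.13184.

\bibitem{LaSc05} U. Lang, T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, Int. Math. Res. Not. 2005, no. 58, 3625--3655.

\bibitem{NeRi11} S. Neuwirth, \'E. Ricard, Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group, Canad. J. Math. 63 (2011), 1161--1187.

\bibitem{Op22} I. Oppenheim, Banach property (T) for $SL_n(\Z)$ and its applications, arXiv:2207.04407.

\bibitem{Pa26} J. Parcet, The impact of Schur multipliers in harmonic analysis and operator algebras, Proceedings of the International Congress of Mathematicians 2026.

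\bibitem{PaRiSa22} J. Parcet, \'E. Ricard, M. de la Salle, Fourier multipliers in $SL_n(\R)$, Duke Math. J. 171 (2022), 1235--1297.

\bibitem{Sa22} M. de la Salle, Analysis on simple Lie groups and lattices, arXiv:2204.12381.

\bibitem{Sa26} M. de la Salle, Kakeya conjecture and high-rank lattice von Neumann algebras, arXiv:2602.14623.

\end{thebibliography}

\end{document}
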